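\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{claim}{Claim}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ba}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\oT}{\overline{T}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
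\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frac}{Frac}

\title{Depth and cohomological dimension\\ in arbitrary regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Local cohomology, Cohomological dimension, Local Picard groups, Mixed characteristic}
\subjclass[2020]{13D45, 14B15, 13A35}

\begin{document}

\begin{abstract}
We prove that $\cd(S,\ba)\le n-3$ for every $n$-dimensional regular local ring $S$ and every ideal $\ba$ with $\depth S/\ba\ge 3$. This settles Varbaro's conjecture in full and, in ramified mixed characteristic, answers a question of Ma. We also remove the finite type hypothesis from the criterion of Dao and Takagi in terms of local Picard groups, and we extend the Peskine--Szpiro bound $\cd(S,\ba)\le n-\depth S/\ba$ to every regular local ring whose residue characteristic $p>0$ is nilpotent in $S/\ba$. Applications concern Lyubeznik numbers, Serre's condition $(S_3)$, and depth four in mixed characteristic.
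\end{abstract}

\maketitle

\section{Introduction}

A basic problem about local cohomology, going back to Grothendieck, is to find the degrees in which it vanishes. For an ideal $\ba$ of a Noetherian ring $S$, the last nonvanishing degree is the \textit{cohomological dimension}
\[
\cd(S,\ba)=\sup\{i \mid H^i_\ba(S)\neq 0\}.
\]
Our subject is how this number is controlled by the depth of $R=S/\ba$ when $(S,\m)$ is a regular local ring of dimension $n$.

If $\depth R\ge1$, the Hartshorne--Lichtenbaum theorem \cite{Ha1} gives $\cd(S,\ba)\le n-1$. If $\depth R\ge 2$, the second vanishing theorem gives $\cd(S,\ba)\le n-2$. The latter is due to Ogus \cite{Og} and Peskine--Szpiro \cite{PS} in equal characteristic, to Zhang \cite{Zh} in unramified mixed characteristic, and to Scheffelin \cite{Sc} in the ramified case. In characteristic $p>0$ one has $\cd(S,\ba)\le n-\depth R$ at every depth \cite{PS}. In characteristic zero this fails at depth four, as the maximal minors of a generic $2\times3$ matrix show. Depth three is the borderline case. Varbaro \cite{Va2} proved the expected bound for homogeneous ideals, and the local statement is the following (see \cite[Question 2.19]{Va1}, and \cite[Conjecture 1.1]{DT} for rings containing a field).

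\begin{conj}\label{conj}
If $S$ is an $n$-dimensional regular local ring and $\depth S/\ba\ge3$, then $\cd(S,\ba)\le n-3$.
\end{conj}

Dao and Takagi \cite{DT} proved this for $S$ essentially of finite type over a field, and Ma \cite{Ma} recently proved it for $S$ unramified of mixed characteristic. Two cases remained: general rings containing $\Q$, such as $\C[[x_1,\dots,x_n]]$, and ramified rings, for which the problem is posed at the end of \cite{Ma}. Our main result covers both.

\begin{thm}[cf.~Corollary \ref{main}]\label{A}
Conjecture \ref{conj} holds for every regular local ring.
\end{thm}

In equal characteristic zero we prove more. The next statement is the main theorem of \cite{DT} without its finite type hypothesis. The ring $R^\dagger$ is defined at the end of this section.

\begin{thm}[cf.~Theorem \ref{char0}]\label{B}
Let $S$ be an $n$-dimensional regular local ring containing $\Q$. Suppose that $\depth R\ge2$ and that $H^2_\m(R)$ has finite length. Then $\cd(S,\ba)\le n-3$ if and only if the Picard group of the punctured spectrum of $R^\dagger$ has finite torsion subgroup.
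\end{thm}

In unramified mixed characteristic, Ma showed that $H^j_\ba(S)$ is a $\Q$-vector space for all $j>\pd_SR$. Without any assumption on ramification we obtain the following.

\begin{thm}[=Theorem \ref{mixed}]\label{C}
Let $S$ be a regular local ring of mixed characteristic $(0,p)$, and put $e=\pd_SR$. Then $H^j_\ba(S)$ is a $\Q$-vector space for $j\ge e+2$, and $H^{e+1}_\ba(S)$ is $p$-divisible. Moreover, $H^{e+1}_\ba(S)$ is a $\Q$-vector space in each of the following cases:
\begin{enumerate}
\item[(a)] $p$ is nilpotent in $R$;
\item[(b)] $\depth R\le 3$;
\item[(c)] the singular locus of $(R^\dagger)_{\rm red}$ has dimension at most one.
\end{enumerate}
In case {\rm(a)} it follows that $\cd(S,\ba)\le \dim S-\depth R$.
\end{thm}

We do not know whether (a)--(c) can be dropped altogether (Question \ref{question}).

A ramified regular ring has too few differential operators for Ma's argument. We write it as $T/(d)$, with $T$ a power series ring over a discrete valuation ring, and reduce to showing that $d$ acts surjectively on one local cohomology module of $T$. In case (a) this follows from Frobenius. In cases (b) and (c), we cover the module by $d$-divisible modules built from absolute integral closures, up to a cokernel supported on curves. That cokernel is handled by the Hartshorne--Lichtenbaum theorem.

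As applications, we extend results of \cite{DT} on Lyubeznik numbers and on Serre's condition $(S_3)$ to all regular local rings containing a field. We also remove the finite type hypothesis from Ma's depth four theorem.

\vspace*{0.75em}

We write $S^\dagger$ for a complete regular local ring, faithfully flat over $S$, with maximal ideal $\m S^\dagger$ and algebraically closed residue field, and we put $R^\dagger=S^\dagger/\ba S^\dagger$. If $S\supset\Q$, the completion of the strict henselization is such a ring. Passing to $S^\dagger$ preserves dimension, depth and cohomological dimension. A module $M$ is \textit{$a$-divisible} if $aM=M$, and $M[a]$ is the kernel of $a$ on $M$. A map is \textit{onto at} a prime $\fq$ if its localization at $\fq$ is surjective. We use the Hartshorne--Lichtenbaum theorem in this form: if $A$ is a complete local domain of dimension $r$ and $\dim A/I\geq 1$, then $H^r_I$ vanishes on all $A$-modules.

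\section{Main results on cohomological dimension}

We begin in equal characteristic zero, where we use algebraic de Rham cohomology as in \cite[Chapters II and III]{Ha2}. Let $X$ be a regular scheme of finite type over $k[[x_1,\dots,x_n]]$, and let $\Omega_X^\bullet$ be its complex of universally finite differentials over $k$. For a closed subscheme $Y$, the group $H^i_\dR(Y)$ is the hypercohomology of the completion of $\Omega^\bullet_X$ along $Y$. It is independent of the embedding and satisfies Mayer--Vietoris for closed covers. If $Y$ is proper over the base, the theorem on formal functions identifies it with the de Rham cohomology of the closed fiber.

\begin{thm}\label{char0}
Let $(S,\m)$ be an $n$-dimensional regular local ring containing $\Q$, and let $R=S/\ba$. Suppose that $\depth R\ge2$ and that $H^2_\m(R)$ has finite length. Let $U$ be the punctured spectrum of $R^\dagger$. Then $\cd(S,\ba)\le n-3$ if and only if the torsion subgroup of $\Pic(U)$ is finite. Both conditions hold if $H^2_\m(R)=0$.
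\end{thm}

\begin{proof}
We may assume that $S=k[[x_1,\dots,x_n]]$ with $k$ algebraically closed, and that $\ba\ne0$. The hypotheses imply that $\dim R\ge3$ and that $U$ is connected. By local duality they also give $\pd R_\fp\le n-3$ for all $\fp\neq\m$. By the first two vanishing theorems, $\cd(S,\ba)\le n-2$ and $H^{n-2}_\ba(S)$ is supported at $\m$. This module is therefore Artinian \cite{Ly1}. Its Matlis dual $N$ is finitely generated, and $\cd(S,\ba)\le n-3$ if and only if $N=0$.

Let $\mathfrak U$ be the formal completion of $\Spec S\setminus\{\m\}$ along $U$. Since $\varprojlim_l H^i_\m(S/\ba^l)$ is the Matlis dual of $H^{n-i}_\ba(S)$, we have
\[
H^0(\mathfrak U,\sO)=S,\qquad H^1(\mathfrak U,\sO)=N.
\]

By \cite{Hi}, there is a composition $\rho\colon X\to\Spec S$ of blow-ups with regular centers such that $\m\sO_X$ is invertible and $\rho^{-1}(V(\ba))$ is a simple normal crossing divisor. Let $E=\bigcup_j E_j$ be the reduced fiber over $\m$, and let $Y$ be the union of the other components of this divisor. Put $Y^\circ=Y\setminus E=\rho^{-1}(U)$ and $Y_0=Y\cap E$. The fibers of $\rho$ are connected, so $Y^\circ$ and $Y$ are connected. Hence so is the reduced projective $k$-scheme $Y_0$. Let $\mathfrak Y$ be the completion of $X\setminus E$ along $Y^\circ$. Since $R\rho_*\sO_X=\sO_{\Spec S}$, the theorem on formal functions gives $H^1(\mathfrak Y,\sO)=N$.

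Let $\Gamma$ run over the connected components of the schemes $E_j\cap Y$. These are effective Cartier divisors on $Y$. Write $\m\sO_Y=\sO_Y(-G)$, where $G=\sum m_\Gamma\Gamma$ and all $m_\Gamma>0$. The line bundle $\sO_Y(-G)$ is globally generated. It is not numerically trivial on $Y_0$, because it maps $Y_0$ onto $\Proj \mathrm{gr}_\m R$. We need two forms of the negativity lemma.

\begin{claim}
(i) If $\sum a_\Gamma\Gamma$, with $a_\Gamma\in\mathbb R$, has degree zero on every curve in $Y_0$, then all $a_\Gamma=0$.

(ii) The map $H^1(Y,\sO_Y)\to H^1(Y^\circ,\sO_Y)$ is injective.
\end{claim}

\begin{proof}[Proof of Claim]
(i) Otherwise, after a change of sign, $\mu=\max a_\Gamma/m_\Gamma$ is positive. The effective divisor $\Delta=\mu G-\sum a_\Gamma\Gamma$ has degree $\le0$ on all curves in $Y_0$. It is nonzero, since $G$ is not numerically trivial, and its support is not all of $Y_0$. By connectedness, some irreducible component of $Y_0$ meets this support without lying in it. Then $\Delta$ has positive degree on a curve in that component, a contradiction.

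(ii) It suffices to show that $\sO_Y(*E)/\sO_Y$ has no nonzero global section. Suppose it has one. For each irreducible component $\Theta$ of $Y_0$, let $b_\Theta\geq 0$ be the pole order of the section and $m_\Theta$ the multiplicity of $G$. As $Y$ is Cohen--Macaulay, $\mu=\max b_\Theta/m_\Theta$ is positive. Choose $l\geq 1$ with $l\mu\in\Z$.

If $g$ is a local lift of the section, then $g^l$ is a local section of $\sO_Y(l\mu G)$. Changing the lift changes $g^l$ by a term of pole order at most $(l-1)b_\Theta<l\mu m_\Theta$ along each $\Theta$. So the restrictions of the $g^l$ to $Y_0$ glue to a nonzero section of $\sO_{Y_0}(l\mu G)$. The dual line bundle is globally generated, so on each $\Theta$ this section is either zero or nowhere vanishing. By connectedness it vanishes nowhere. This makes $G$ numerically trivial, a contradiction.
\end{proof}

By Mayer--Vietoris, the cohomology of $Y$ is computed by the intersections of its components. These are regular and meet $E$ transversally. The residue sequences on them (logarithmic forms in the de Rham case, purity in the \'etale case) combine to give exact sequences
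\begin{gather*}
0\to H^1_\dR(Y)\to H^1_\dR(Y^\circ)\to\textstyle\bigoplus_\Gamma k\to H^2_\dR(Y),\\
0\to H^1(Y,\mu_\ell)\to H^1(Y^\circ,\mu_\ell)\to\textstyle\bigoplus_\Gamma \Z/\ell\to H^2(Y,\mu_\ell)
\end{gather*}
for all $\ell\geq1$. The last maps send $\Gamma$ to its Chern class, up to sign. By (i), the intersection numbers of the $\Gamma$ with finitely many suitable curves form an injective integer matrix. So the last map is injective in the first sequence, and its kernel in the second has order bounded by a constant $c$ independent of $\ell$. Using proper base change, we get
\begin{equation}\label{compare}
H^1_\dR(Y^\circ)\cong H^1_\dR(Y)\cong H^1_\dR(Y_0),\qquad
1\le\frac{|H^1(Y^\circ,\mu_\ell)|}{|H^1(Y_0,\mu_\ell)|}\le c.
\end{equation}

Now consider the natural map $\alpha\colon H^1_\dR(Y^\circ)\to H^1(Y^\circ,\sO_Y)$. It factors as
\[
H^1_\dR(Y^\circ)\to N\to H^1(U,\sO_U)=H^2_\m(R)\to H^1(Y^\circ,\sO_Y).
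\]
Thus $\alpha=0$ if $N=0$ or if $H^2_\m(R)=0$.

Suppose that $\alpha=0$. By (ii) and \eqref{compare}, the map $H^1_\dR(Y_0)\to H^1(Y_0,\sO_{Y_0})$ is zero. Apply the Lefschetz principle to the projective scheme $Y_0$. Over $\C$, the exponential sequence embeds $H^1(Y_0,\Z)$ in $H^1(Y_0,\sO_{Y_0})$, as in \cite{Va2}. Hence the Betti number $b_1(Y_0)$ is zero.

Suppose that $b_1(Y_0)=0$. The de Rham differential gives $N$ an integrable connection. Being finitely generated over $k[[x_1,\dots,x_n]]$, $N$ is generated by its horizontal elements. The complex $H^0(\mathfrak U,\Omega^\bullet)=\Omega^\bullet_S$ is exact in positive degrees, so each horizontal element lifts to $H^1_\dR(U)$. It therefore lies in the image of $H^1_\dR(Y^\circ)$, which is zero by \eqref{compare}. Hence $N=0$.

We have shown that $N=0$ if and only if $b_1(Y_0)=0$, and that both hold when $H^2_\m(R)=0$. Finally, the group $H^0(U,\sO_U^\times)=R^\times$ is divisible, and blow-ups with regular centers do not change $H^1(-,\mu_\ell)$. So
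\[
\Pic(U)[\ell]\cong H^1(U,\mu_\ell)\cong H^1(Y^\circ,\mu_\ell).
\]
By \eqref{compare}, the orders of these groups are bounded exactly when $b_1(Y_0)=0$.
\end{proof}

Next we turn to mixed characteristic. We first recall two facts from characteristic $p$. The first is the Frobenius argument of \cite{PS}.

\begin{lem}\label{PS}
Let $A$ be a Noetherian ring of characteristic $p$ and $I$ an ideal. Let $L$ be a complex of finite free modules in homological degrees $0,\dots,e$, exact outside $V(I)$, with $L_0=A$ and $H_0(L)=A/I$. For $q=p^s$, let $L^{(q)}$ be its $s$-th Frobenius pullback. Then the natural map $\Ext^j_A(A/I^{[q]},A)\to H^j_I(A)$ factors through $H^j(\Hom(L^{(q)},A))$. In particular, $H^j_I(A)=0$ for $j>e$.
\end{lem}

\begin{proof}
The complex $L^{(q)}$ is exact outside $V(I)$, and the map $A\to A/I^{[q]}$ factors through it. Dualize. Since $\Hom(L^{(q)},A)$ has $I$-power torsion cohomology, its map to $A$ lifts uniquely to $R\Gamma_I(A)$. This gives the factorization. The last assertion follows by letting $q$ grow.
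\end{proof}

For the second, let $k$ be perfect and let $\cM$ be an $F$-finite $F$-module over $k[[X_1,\dots,X_n]]$, for instance a local cohomology module of this ring. By \cite[Theorems 2.8, 3.2, 3.5 and \S5]{Ly2}:
\begin{itemize}
\item every $F$-submodule and $F$-quotient of $\cM$ is $F$-finite;
\item $\cM$ has finite length both as an $F$-module and as a $D$-module;
\item $\cM$ has a smallest \textit{root} $\cM_0$, a root being a finitely generated submodule $N$ with $N\subset F^*N$ and $\bigcup_sF^{s*}N=\cM$.
\end{itemize}
Each $m\in\cM$ is uniquely a sum $\sum_b X^bF^s(m_b)$ over exponents $0\le b_i<p^s$. We call the $m_b$ the \textit{components of level $s$} of $m$.

\begin{lem}[cf.~\cite{ABL}]\label{root}
For each $s$, the module $\cM_0$ is spanned by the level $s$ components of any set of its generators. Moreover, $\cM_0$ generates $\cM$ as a $D$-module.
\end{lem}

\begin{proof}
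The level one components span the smallest submodule $N$ with $\cM_0\subset F^*N$. Then $N\subset\cM_0\subset F^*N$, so $N$ is a root and $N=\cM_0$. Iterating gives the first assertion. The maps $m\mapsto F^s(m_b)$ are differential operators, so $D\cM_0\supset F^{s*}\cM_0$ for all $s$.
\end{proof}

Until Theorem \ref{mixed}, $S$ is a complete regular local ring of dimension $n$ and mixed characteristic $(0,p)$, with algebraically closed residue field $k$. Let $W=W(k)$, and let $V\subset S$ be a discrete valuation ring finite over $W$, with uniformizer $\pi$. A regular system of parameters of $S$ gives a presentation
\[
S=T/(d),\qquad T=V[[X_1,\dots,X_n]],\qquad d=\pi-f,\quad f\in(X_1,\dots,X_n).
\]
We put $\oT=T/\pi T$ and also write $\m$ for the maximal ideal of $T$. Let $D=\bigoplus_b T\partial^{[b]}$ be the ring of $V$-linear differential operators of $T$. For a $T$-module $M$, put
\[
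M_\infty=\bigcap\nolimits_{l\geq 1} d^lM .
\]
A $T$-linear map $M'\to M$ carries $M'_\infty$ into $M_\infty$. If $M$ is a $D$-module, then $M_\infty$ is a $D$-submodule, because an operator of order $r$ maps $d^{l+r}M$ into $d^lM$.

\begin{prop}\label{reduction}
Let $\ba\subset S$ be an ideal with $\pd_SS/\ba=e$, let $\bb\subset T$ be its preimage, and put $M=H^{e+1}_\bb(T)$.
\begin{enumerate}
\item $H^j_\ba(S)$ is $\pi$-divisible for $j\ge e+1$ and $\pi$-torsion-free for $j\ge e+2$.
\item If $M/dM$ is killed by a power of $\pi$, then $H^{e+1}_\ba(S)$ is $\pi$-torsion-free.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{PS} to the minimal free resolution of $S/\ba$, reduced modulo $\pi$. It gives $H^j_\ba(S/\pi S)=0$ for $j>e$, and (1) follows.

For (2), we first show that $H^{e+2}_\bb(T)$ is $\pi$-torsion-free. This is the argument of Ma \cite{Ma}, with $V$ in place of $W$. The minimal free resolution $L$ of $T/\bb$ over $T$ has length $e+1$. Put $\cM=H^{e+1}_\bb(\oT)$, and let $N\subset\cM$ be the image of $H^{e+1}(\Hom(L,\oT))$. By Lemma \ref{PS}, $\cM_0\subset F^{s*}N$ for large $s$. Hence $\cM_0\subset N$ by Lemma \ref{root}.

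The map $H^{e+1}(\Hom(L,T))\to H^{e+1}(\Hom(L,\oT))$ is surjective, since $e+1$ is the top degree. So the image of the $D$-linear map $M\to\cM$ contains $\cM_0$, and is therefore all of $\cM$. Thus $\pi$ is injective on $H^{e+2}_\bb(T)$.

Now consider the exact sequence
\[
0\to M/dM\to H^{e+1}_\ba(S)\to H^{e+2}_\bb(T).
\]
The middle term is $\pi$-divisible and the last is $\pi$-torsion-free. So $M/dM$ is $\pi$-divisible. If a power of $\pi$ kills it, then it is zero, and (2) follows.
\end{proof}

We verify the hypothesis of (2) first for ideals supported in the special fiber.

\begin{prop}\label{vertical}
Suppose that $V=W$ and $\pi=p$. Let $\bb\subset T$ be an ideal whose radical contains $p$ and $d$, and let $M=H^j_\bb(T)$ for any $j$. Then $p^aM\subset dM$ for some $a$.
\end{prop}

\begin{proof}
Let $\varphi$ be the Frobenius lift on $T$ with $\varphi(X_i)=X_i^p$. It is finite free, and $\sqrt{\varphi(\bb)T}=\sqrt\bb$, so $\varphi^*M\cong M$. Thus each $m\in M$ is uniquely a sum $\sum_bX^b\varphi^s(m_b)$ with $0\le b_i<p^s$.

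The module $M[p]$ is an $F$-module quotient of $H^{j-1}_\bb(\oT)$, so its chain of $F$-submodules $(p^aM)[p]$ stabilizes. Fix $a$ in the stable range and put $M'=p^aM$. Every element of $M'[p]$ is divisible in $M'$ by all powers of $p$. By induction on the order of an element, $M'$ is $p$-divisible. Let $\cM_0$ be the smallest root of $\cM=M'[p]$.

Fix $l\geq1$ and $m\in\cM_0$, and write $m=p^ly$ with $y\in M'$. We have $\varphi^s(f)=f^{p^s}+p\delta_s$ with $\delta_s\in(X_1,\dots,X_n)$. Hence
\[
\varphi^s(d)=pu_s-f^{p^s},\qquad\text{where } u_s=1-\delta_s\text{ is a unit}.
\]
Since $f=p-d\in\sqrt\bb$, we have $f^{p^s}y=0$ for large $s$. Then $m=\varphi^s(d^l)\,u_s^{-l}y$. So the level $s$ components of $m$ are $d^l$ times those of $u_s^{-l}y$, and lie in $d^lM'$.

Apply this to finitely many generators of $\cM_0$. Lemma \ref{root} gives $\cM_0\subset d^lM'$ for all $l$, and then $M'[p]=D\cM_0\subset M'_\infty\subset dM'$. Since $M'$ is $p$-divisible, induction on $i$ gives $M'[p^i]\subset dM'$ for all $i$. Thus $M'=dM'$.
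\end{proof}

No Frobenius lift is available for general ideals. The next proposition uses only the $D$-module structure, at the cost of a restriction on the support. It requires taking $V$ to be the integral closure of $W$ in $S$. This ring is finite over $W$, because $S$ is finite over a power series ring over $W$. With this choice, $\Frac V$ is algebraically closed in $\Frac S$.

\begin{prop}\label{curves}
Let $V$ be the integral closure of $W$ in $S$. Let $M$ be a $d$-power torsion $D$-module such that $M/\pi M$ has finite length over $D$, and such that $M_\fq=0$ whenever $\dim T/\fq\ge2$. Then $\pi^aM\subset dM$ for some $a$.
\end{prop}

\begin{proof}
Sums and extensions of $d$-divisible modules are $d$-divisible. After dividing by the largest $d$-divisible $D$-submodule, we may therefore assume that $M$ has no nonzero $d$-divisible $D$-submodule. We show that a power of $\pi$ kills $M$.

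Let $\Lambda$ be a finite $T$-algebra and $\Omega$ a $\Lambda$-module. A nonzero $T$-linear map $\Omega\to M$ induces a nonzero $D$-linear map $D\otimes_T\Omega\to M$. In that case $D\otimes_T\Omega$ cannot be $d$-divisible. As a $T$-bimodule, $D\cong H^n_{h}(T\widehat\otimes_VT)$, where $h=(X_i\otimes1-1\otimes X_i)_{1\le i\le n}$. Since $H^n_h$ is right exact, the cokernel of $d$ on $D\otimes_T\Omega$ is
\begin{equation}\label{coker}
H^n_h\bigl((S\widehat\otimes_V\Lambda)\otimes_\Lambda\Omega\bigr).
\end{equation}
We use three choices of $\Lambda$.

For $\Lambda=\Omega=k$, the module \eqref{coker} vanishes because $\dim S/\pi S<n$. So $\m$ is not an associated prime of $M$.

Suppose that $\fp$ is an associated prime of $M$ with $\pi\notin\fp$. Take $\Lambda=\Omega$ to be the normalization of $T/\fp$. It is a discrete valuation ring finite over $V$, and it embeds in $T/\fp$ as a $T$-module. By the choice of $V$, the ring $S\otimes_V\Lambda$ is a complete local domain of dimension $n$. Its quotient by $h$ is $\Lambda$, since $d\in\fp$. So \eqref{coker} vanishes by the Hartshorne--Lichtenbaum theorem, a contradiction. Hence $M$ is $\pi$-power torsion.

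As $M/\pi M$ has finite length, there is an $a$ such that multiplication by $\pi$ maps $\pi^bM/\pi^{b+1}M$ isomorphically onto $\pi^{b+1}M/\pi^{b+2}M$ for all $b\ge a$. Since $M$ is $\pi$-power torsion, these quotients vanish. So $M'=\pi^aM$ is $\pi$-divisible.

Suppose that $M'\ne0$, and let $\fp$ be an associated prime of $M'$. Then $\pi\in\fp$ and $\dim T/\fp=1$. By Frobenius descent for the $D$-module $M'_\fp[\pi]$, its elements killed by $\fp^{[q]}$ form a free module over the Gorenstein Artinian ring $\oT_\fp/\fp^{[q]}\oT_\fp$, for every $q=p^s$. Hence $M'_\fp[\pi]$ is injective over $\oT_\fp$. As $M'_\fp$ is $\pi$-divisible and $\fp$-power torsion, it is injective over $T_\fp$.

Let $k[[z]]$ be the normalization of $T/\fp$, and lift $T\to k[[z]]$ to a finite $V$-algebra map $T\to\Lambda=V[[z]]$. Put $\Omega=\Hom_T(\Lambda,M')$. Then $\Omega[1/z]=\Hom_{T_\fp}(\Lambda_{(\pi)},M'_\fp)$ is nonzero and $\pi$-divisible. In particular, evaluation at $1$ is a nonzero map $\Omega\to M$. We reach a contradiction by showing that $H^n_h(C)=0$ for $C=S[[z]]\otimes_\Lambda\Omega$.

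Choose a prime factor $g$ of $\pi$ in $S$ that lies in $\fp S$. The complete local domain $(S/gS)[[z]]$ has dimension $n$, and its quotient by $h$ is $k[[z]]$. By the Hartshorne--Lichtenbaum theorem, $H^n_h$ vanishes on the $g$-power torsion submodule of $C$.

Let $C'$ be the quotient of $C$ by that submodule. Then $g$ acts bijectively on $C'[1/z]$, since $C[1/z]$ is $\pi$-divisible. Let $y=(y_1,\dots,y_{n-1})$ be a system of parameters of $S/\pi S$. On $H^{n-1}_y(C'[1/z])$ the element $g$ is both bijective and locally nilpotent, so this module is zero. Hence its quotient $H^n_{(y,z)}(C')$ is zero. The support of $C'$ lies in the $n$-dimensional scheme $V(\pi)\subset\Spec S[[z]]$, on which $(y,z)$ defines the closed point. So $H^n_{(y,z)}(C')$ surjects onto $H^n_h(C')$, and $H^n_h(C)=0$.
\end{proof}

To reduce to this situation we need a supply of $d$-divisible modules. Here $V$ is again arbitrary. For a $T$-module $C$, put
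\[
\omega^i(C)=\Hom_V\bigl(H^i_\m(C),\Frac(V)/V\bigr).
\]
If $C$ is finitely generated, local duality gives $\omega^i(C)=\Ext_T^{n+1-i}(C,T)$. Hence $\varinjlim_l\omega^i(T/\bb^l)=H^{n+1-i}_\bb(T)$.

Let $\fp\ni d$ be a prime of $T$, let $A=T/\fp$ and $r=\dim A$, and let $B$ be the $p$-adic completion of an absolute integral closure of $A$. Then $B$ is a local perfectoid ring. It is a big Cohen--Macaulay $A$-algebra, by Hochster--Huneke \cite{HH} in characteristic $p$ and by Bhatt \cite[Theorem 5.1 and Corollary 5.17]{Bh} in mixed characteristic. In particular,
\begin{equation}\label{CM}
H^i_\m(B)=0\ \text{ for } i<r,\qquad H^r_\m(A)\to H^r_\m(B)\ \text{ is nonzero}.
\end{equation}

We thicken $B$ as in the construction of the period ring $\sO A_{\inf}$; see \cite[\S3]{BMS} for background. Put $\mathbf A=W(B^\flat)\otimes_WV$. The kernel of Fontaine's map $\mathbf A\to B$ is generated by the nonzerodivisor $\xi=\pi-[\pi^\flat]$. Let $J$ be the kernel of $\mathbf A[X_1,\dots,X_n]\to B$. It is generated by the regular sequence $\xi,h_1,\dots,h_n$, where $h_i$ is $X_i$ minus a lift to $\mathbf A$ of its image in $B$. Define
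\[
P_l(B)=\mathbf A[X_1,\dots,X_n]/J^l .
\]
This ring is $p$-adically complete. The maps $V[X]/p^a\to T/p^a$ are formally \'etale, being flat and relatively perfect modulo $\pi$. So $P_l(B)$ has a unique $T$-algebra structure that extends $V[X]\to P_l(B)$ and lifts $T\to B$. The construction is functorial in $B$, and it also applies to perfect fields of characteristic $p$ over $A$.

By Taylor's formula, the class of $u\in\fp$ in $J/J^2$ has the form
\begin{equation}\label{taylor}
c(u)\,\xi+\textstyle\sum_i(\partial_iu)\,h_i,\qquad c(u)\in B.
\end{equation}
Specializing along $B\to k$ shows that $c(d)$ is a unit. Therefore
\[
\textstyle\bigoplus_jJ^j/J^{j+1}=B[d,h_1,\dots,h_n]
\]
is a polynomial ring. Thus multiplication by $d$ is an injection $P_l(B)\to P_{l+1}(B)$. Its cokernel, like $P_l(B)$ itself, has a finite filtration whose quotients are finite free $B$-modules. By \eqref{CM}, none of these modules has local cohomology in degrees below $r$.

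\begin{lem}\label{test}
The module $G(B)=\varinjlim_l\omega^r(P_l(B))$ is $d$-divisible. The map $G(B)\to H^{n+1-r}_\fp(T)$ induced by the maps $T/\fp^l\to P_l(B)$ is onto at every prime $\fq\supset\fp$ for which $A_\fq$ is regular.
\end{lem}

\begin{proof}
By the preceding paragraph, $d\colon P_l(B)\to P_{l+1}(B)$ induces a surjection on $\omega^r$. Multiplication by $d$ on $P_{l+1}(B)$ is the projection to $P_l(B)$ followed by this map. So $G(B)$ is $d$-divisible.

The first step toward the second assertion is a form of the adjunction argument for test modules in \cite{MSTWW}.

\begin{claim}
The map $\omega^r(B)\to\omega^r(A)$ is onto at $\fq$.
\end{claim}

\begin{proof}[Proof of Claim]
We use induction on $\dim A_\fq$. The module $\omega^r(A)$ is torsion-free of rank one over $A$, so the case $\dim A_\fq=0$ follows from \eqref{CM}.

Otherwise choose a prime $\fp_1\subset\fq A$ of $A$ that is generated at $\fq$ by a regular parameter $u\in\fp_1$. Let $B_1$ be the ring attached to $A_1=A/\fp_1$, and choose an $A$-algebra surjection $B\to B_1$, with kernel $B'$. By \eqref{CM}, the map $\omega^r(B')\to\omega^{r-1}(B_1)$ is surjective. By induction, $\omega^{r-1}(B_1)\to\omega^{r-1}(A_1)$ is onto at $\fq$. At $\fq$, the module $\omega^{r-1}(A_1)$ is the quotient of $\omega^r(\fp_1)$ by $u$. So $\omega^r(B')\to\omega^r(\fp_1)$ is onto at $\fq$, by Nakayama's lemma.

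Multiplication by $u$ gives compatible maps $B\to B'$ and $A\to\fp_1$, and the latter is an isomorphism at $\fq$. The claim follows.
\end{proof}

Next we show that $(\fp/\fp^2)\otimes_AB\to J/J^2$ is split injective at $\fq$. There it is a map of finite free $B_\fq$-modules, so it suffices to prove injectivity over each residue field $\kappa$ of $B_\fq$. Let $\fq'\subset\fq$ be the kernel of $T\to\kappa$. Since $A_{\fq'}$ is regular, $\fp/\fp^2\otimes\kappa$ injects into $\fq'/\fq'^2\otimes\kappa$.

If $\kappa$ has characteristic zero, the Jacobian criterion \cite[\S30]{Mat} says that $u\mapsto(\partial_iu)_i$ is injective on $\fq'/\fq'^2\otimes\kappa$, and we conclude by \eqref{taylor}. If $\kappa$ has characteristic $p$, it is perfect, and we map further to $P_2(\kappa)$. There formula \eqref{taylor} applies to all $u\in\fq'$, and it sends $\pi$ to $\xi$. By the Jacobian criterion for $\oT$, the coefficients of the $h_i$ are injective on the quotient of $\fq'/\fq'^2\otimes\kappa$ by $\pi$. This proves injectivity.

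Taking symmetric powers, we see that $(\fp^j/\fp^{j+1})\otimes_AB\to J^j/J^{j+1}$ is split injective at $\fq$ for all $j$. After clearing denominators, we find a map $\fp^j/\fp^{j+1}\to A^{\oplus a}$, bijective at $\fq$, whose composite with $A^{\oplus a}\to B^{\oplus a}$ factors through $J^j/J^{j+1}$. By the claim, $\omega^r(J^j/J^{j+1})\to\omega^r(\fp^j/\fp^{j+1})$ is onto at $\fq$.

Finally, $\omega^r(P_{j+1}(B))\to\omega^r(J^j/J^{j+1})$ is surjective, because $H^{r-1}_\m(P_j(B))=0$. Induction on $l$ now shows that $\omega^r(P_l(B))\to\omega^r(T/\fp^l)$ is onto at $\fq$.
\end{proof}

\begin{prop}\label{cover}
Let $Z\subset V(d)$ be a reduced closed subscheme of $\Spec T$, let $t\ge1$, and put $M=H^{n+1-t}_Z(T)$. Then $(M/M_\infty)_\fq=0$ in each of the following cases:
\begin{enumerate}
\item $\fq$ is not a singular point of $Z$;
\item $\dim T/\fq\ge t-1$.
\end{enumerate}
\end{prop}

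\begin{proof}
Put $c=n+1-t$, and write $M(Z')=H^c_{Z'}(T)$ for any closed set $Z'$. In case (1), $M_\fq=0$ unless $\fq$ lies on a component of $Z$ of dimension $t$. Lemma \ref{test} then applies to that component.

For (2), we use the minimal injective resolution of $T$, whose $c$-th term is $\bigoplus_{\mathrm{ht}\,\fp=c}E(T/\fp)$. A cocycle supported in $Z$ involves finitely many primes. So $M(Z)$ is the sum of the images of the modules $M(Z')$, where $Z'\subset Z$ has pure dimension $t$. We may thus assume that $Z$ has pure dimension $t$. By (1), we may also assume that $\fq\in Z$ and $\dim T/\fq=t-1$.

\begin{claim}
If the assertion holds at $\fq$ for each irreducible component of $Z$, then it holds at $\fq$ for $Z$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $Z_i=V(\fp_i)$ be the components through $\fq$. Then $M(Z)_\fq$ is the kernel of $\bigoplus_iE(T/\fp_i)\to E(T/\fq)$. Each map $E(T/\fp_i)\to E(T/\fq)$ is surjective, since its cokernel $H^{c+1}_{\fp_i}(T_\fq)$ vanishes by the Hartshorne--Lichtenbaum theorem. So the kernel is spanned by elements involving at most two indices, and we may assume that $Z=Z_1\cup Z_2$.

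Let $B_1$, $B_2$ and $B_0$ be the rings attached to $\fp_1$, $\fp_2$ and $\fq$. Choose $T$-algebra surjections $B_i\to B_0$, and define $Q_l$ by the exact sequence
\[
0\to Q_l\to P_l(B_1)\oplus P_l(B_2)\to P_l(B_0)\to0,
\]
where the last map is the difference. By \eqref{CM} and the snake lemma, $d\colon Q_l\to Q_{l+1}$ is injective, and its cokernel has no local cohomology in degrees below $t$. As in Lemma \ref{test}, the module $G=\varinjlim_l\omega^t(Q_l)$ is $d$-divisible. Also, the connecting map $G\to G(B_0)$ is surjective, since $\omega^{t-1}(P_l(B_i))=0$ for $i=1,2$.

The sequence
\[
0\to T/(\fp_1^l\cap\fp_2^l)\to T/\fp_1^l\oplus T/\fp_2^l\to T/(\fp_1^l+\fp_2^l)\to0
\]
maps to the sequence defining $Q_l$. This gives a map $G\to M(Z)$, whose image lies in $M(Z)_\infty$. Consider the Mayer--Vietoris sequence
\[
M(Z_1)\oplus M(Z_2)\to M(Z)\to H^{c+1}_{Z_1\cap Z_2}(T).
\]
The resulting map from $G$ to the last term is the composite $G\to G(B_0)\to H^{c+1}_\fq(T)\to H^{c+1}_{Z_1\cap Z_2}(T)$. It is onto at $\fq$ by Lemma \ref{test}. So $M(Z)_\fq$ is spanned by the images of $G$, $M(Z_1)$ and $M(Z_2)$, which proves the claim.
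\end{proof}

A normal scheme is regular in codimension one. So (1) and the claim prove (2) for every $Z$ of dimension $t$ whose $t$-dimensional components are normal, in every ring $T$ of the form considered. By the claim, it remains to treat an irreducible $Z=\Spec A$, with $A=T/\fp$.

Choose a power series ring $A_0\subset A$ over $V$ or $k$, with $A$ finite over $A_0$. Let $A'$ be the normalization of $A_0$ in a finite normal extension of $\Frac A_0$ containing $\Frac A$. Write $A'=A_0[[U_1,\dots,U_m]]/\mathfrak k$. Put $T'=T[[U_1,\dots,U_m]]$, and define $\fc\subset T'$ by $T'/\fc=A\otimes_{A_0}A'$. Each $t$-dimensional component of $V(\fc)$ is isomorphic to $\Spec A'$, because the field extension is normal. So the case already proved applies to
\[
M'=H^{c+m}_\fc(T')=\varinjlim\nolimits_l\omega^t(T'/\fc^l).
\]
Since $V(\fc)\to Z$ is finite, it gives $(M'/M'_\infty)\otimes_TT_\fq=0$. The ring maps $T/\fp^l\to T'/\fc^l$ induce a $T$-linear map $M'\to M$. It suffices to show that this map is onto at $\fq$.

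Choose a prime $\mathfrak Q\supset\fc$ over $\fq$. The corresponding prime of $A'$ has height one, so $A'$ is regular there and $\mathfrak k$ is locally generated by $m$ elements. Hence $\fc T'_{\mathfrak Q}=\fp T'_{\mathfrak Q}+(g_1,\dots,g_m)$ for some $g_i$. The ring $C=\widehat{T'_{\mathfrak Q}}/(g_1,\dots,g_m)$ is finite over $\widehat{T_\fq}$, and $\dim T'_{\mathfrak Q}=\dim T_\fq+m$. So $C$ is Cohen--Macaulay of dimension $\dim T_\fq$, and hence free over $\widehat{T_\fq}$.

The split injection $\widehat{T_\fq}/\fp^l\widehat{T_\fq}\to C/\fp^lC$ factors through $(T'/\fc^l)\otimes_T\widehat{T_\fq}$. Therefore $\Ext^c_T(T'/\fc^l,T)\to\Ext^c_T(T/\fp^l,T)$ is onto at $\fq$ for every $l$, as required.
\end{proof}

We can now prove the main results.

\begin{thm}\label{mixed}
Let $S$ be a regular local ring of mixed characteristic $(0,p)$, let $R=S/\ba$, and put $e=\pd_SR$. Then $H^j_\ba(S)$ is a $\Q$-vector space for $j\ge e+2$, and $H^{e+1}_\ba(S)$ is $p$-divisible. Moreover, $H^{e+1}_\ba(S)$ is a $\Q$-vector space in each of the following cases:
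\begin{enumerate}
\item[(a)] $p$ is nilpotent in $R$;
\item[(b)] $\depth R\le 3$;
\item[(c)] the singular locus of $(R^\dagger)_{\rm red}$ has dimension at most one.
\end{enumerate}
In case {\rm(a)} it follows that $\cd(S,\ba)\le \dim S-\depth R$.
\end{thm}

\begin{proof}
We may assume that $S=S^\dagger$. Put $n=\dim S$ and $t=\depth R=n-e$. The first assertion is Proposition \ref{reduction} (1). If $t=0$, then $H^{e+1}_\ba(S)=0$, so assume $t\geq1$. By Proposition \ref{reduction} (2), it suffices to show, for one choice of $V$, that a power of $\pi$ kills $M/dM$, where $M=H^{n+1-t}_\bb(T)$.

In case (a), take $V=W$ and apply Proposition \ref{vertical}. The modules $H^j_\ba(S)$ with $j>e$ are then both $p$-power torsion and $\Q$-vector spaces, so they vanish.

In cases (b) and (c), let $V$ be the integral closure of $W$ in $S$. By Proposition \ref{cover}, the $D$-module $M/M_\infty$ vanishes at every prime $\fq$ with $\dim T/\fq\ge2$. Its reduction modulo $\pi$ is a quotient of $M/\pi M\subset H^{e+1}_\bb(\oT)$, so it has finite length over $D$. Proposition \ref{curves} applied to $M/M_\infty$ gives $\pi^aM\subset dM+M_\infty=dM$.
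\end{proof}

\begin{cor}\label{main}
Let $S$ be any regular local ring of dimension $n$, and let $R=S/\ba$. Then
\[
\cd(S,\ba)\le\max\{\pd_SR,\ n-3\}.
\]
In particular, if $\depth R\ge3$, then $\cd(S,\ba)\le n-3$.
\end{cor}

\begin{proof}
In characteristic $p$ this is the theorem of Peskine and Szpiro. If $S\supset\Q$, it follows from the first two vanishing theorems when $\depth R\le2$, and from Theorem \ref{char0} when $\depth R\ge 3$.

In mixed characteristic, let $e=\pd_SR$ and $j>\max\{e,n-3\}$. Either $\depth R\le3$ or $j\ge e+2$, so $H^j_\ba(S)$ is a $\Q$-vector space by Theorem \ref{mixed}. It vanishes at all primes not containing $p$, by the equal characteristic zero case. Hence it is zero.
\end{proof}

\begin{rem}
Suppose that $p$ is nilpotent in $R$, that $S=S^\dagger$, and that $V=W$. Then Proposition \ref{vertical} also gives $\cd(S,\ba)\le \cd(\oT,\bb\oT)$, which extends \cite[Theorem 6.6]{Zh} to ramified rings. Indeed, put $c=\cd(\oT,\bb\oT)$. The $p$-power torsion modules $H^j_\bb(T)$ vanish for $j>c+1$. The module $H^{c+1}_\bb(T)$ is $p$-divisible, and hence $d$-divisible. So $H^j_\ba(S)=0$ for $j>c$.
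\end{rem}

\section{Applications}

We first bound the supports of local cohomology modules. Recall that when $S$ contains a field, the Lyubeznik numbers of $R$ are $\lambda_{i,j}(R)=\dim_{S/\m}\Ext^i_S(S/\m,H^{n-j}_\ba(S))$. The following extends \cite[Proposition 3.2]{DT}.

\begin{prop}
Let $S$ be any regular local ring of dimension $n$, let $R=S/\ba$, and let $j<\depth R$. Then $\dim\Supp H^{n-j}_\ba(S)\le j-3$, where the empty set has dimension $-\infty$. If $S$ contains a field, then $\lambda_{i,j}(R)=0$ for all $i\ge j-2$.
\end{prop}

\begin{proof}
If $\dim S/\fp\ge j-2$, then $\dim S_\fp-3$ and $\pd R_\fp$ are both less than $n-j$. So $H^{n-j}_\ba(S)_\fp=0$ by Corollary \ref{main}. In equal characteristic, the injective dimension of $H^{n-j}_\ba(S)$ is at most the dimension of its support \cite{Ly1,Ly2}. This gives the second assertion.
\end{proof}

The next bound was proved in \cite[Theorem 3.8 (2)]{DT} for rings essentially of finite type over a field.

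\begin{thm}
Let $S$ be an $n$-dimensional regular local ring containing a field, and let $\ba$ be an ideal of height $c\geq 1$. If $S/\ba$ satisfies $(S_3)$ and has dimension at least two, then
\[
\cd(S,\ba)\le n-2-\Big\lfloor\frac{n-3}{c}\Big\rfloor .
\]
\end{thm}

\begin{proof}
The proof in \cite{DT} applies the Huneke--Lyubeznik induction theorem \cite[Theorem 3.7]{DT}, which holds for all regular local rings containing a field. The finite type hypothesis is used only to obtain $\cd(S_\fp,\ba S_\fp)\le\dim S_\fp-3$ for primes $\fp\supset\ba$ with $c+3\le\dim S_\fp\le2c+2$. At these primes $\depth (S/\ba)_\fp\geq 3$, so Corollary \ref{main} supplies the inequality.
\end{proof}

In mixed characteristic one can often go one step further. Case (1) below was proved by Ma \cite{Ma} for $S$ essentially of finite type over a discrete valuation ring.

\begin{prop}
Let $S$ be an $n$-dimensional regular local ring of mixed characteristic $(0,p)$, and suppose that $\depth R\ge4$. Then $\cd(S,\ba)\le n-4$ in each of the following cases:
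\begin{enumerate}
\item $S$ is unramified;
\item $p$ is nilpotent in $R$;
\item the singular locus of $(R^\dagger)_{\rm red}$ has dimension at most one;
\item $\depth R\ge5$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $j\ge n-3$, so that $j>\pd_SR$. Then $H^j_\ba(S)$ is a $\Q$-vector space. In case (1) this is Ma's theorem quoted in the introduction, and in the other cases it is Theorem \ref{mixed}. If $p\notin\fp$, then $\dim S_\fp\le n-1$ and $\pd R_\fp\le n-4$. So $H^j_\ba(S)_\fp=0$ by Corollary \ref{main}, and hence $H^j_\ba(S)=0$.
\end{proof}

The conclusion in case (4) cannot be improved. The maximal minors of a generic $2\times3$ matrix over $\Z_p$ give $n=7$, $\depth R=5$ and $\cd(S,\ba)=3$, as noted in \cite{Ma}.

One cohomological degree is left undecided by Theorem \ref{mixed}.

\begin{ques}\label{question}
Let $S$ be a ramified regular local ring, and let $e=\pd_SS/\ba$. Is $H^{e+1}_\ba(S)$ always $p$-torsion-free?
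\end{ques}

A positive answer would extend Ma's theorem to all regular local rings, and would give $\cd(S,\ba)\le n-4$ whenever $\depth R\ge4$ in mixed characteristic. Proposition \ref{cover} confines the support of $M/M_\infty$ to singular points of dimension at most $\depth R-2$. The first case beyond our method is therefore depth four, with a singular locus of dimension at least two.

\end{document}
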